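\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\one}{\mathbf 1}
\newcommand{\kk}{\Bbbk}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\PP}{\mathcal P}
\newcommand{\Vect}{\mathtt{Vect}}
\newcommand{\sVect}{\mathtt{sVect}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}

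\begin{document}
\title{Deligne categories and incompressible tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of characteristic zero, we construct a pre-Tannakian category of superexponential growth such that every tensor functor from it to a pre-Tannakian category is fully faithful. It is thus incompressible in the original sense of Benson and Etingof. The only previously known examples in characteristic zero were $\Vect$ and $\sVect$.

Consequently the Deligne categories $\Rep(\underline{GL}_t)$ and $\Rep(\underline P)$ admit tensor functors to incompressible categories. The conjecture of Coulembier, Etingof and Ostrik that incompressible categories have moderate growth therefore fails for the original notion. We do not decide it for the stricter notion in which they state it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
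\tableofcontents

\section{Introduction}
\subsection{}
By Deligne's theorem \cite{D1}, a pre-Tannakian category of moderate growth in characteristic zero has a tensor functor to $\sVect$. Categories of faster growth include $\Rep(\underline{GL}_t)$ and $\Rep(\underline S_t)$ \cite{D2,EHS}, the periplectic category $\Rep(\underline P)$ of Entova-Aizenbud and Serganova \cite{ES}, and the oligomorphic categories of \cite{HS}.

Each of these can be ``restricted to a subgroup'', that is, mapped to a pre-Tannakian category in which its objects have more morphisms. For instance, \cite{ES} gives a functor $\Rep(\underline P)\to\sVect\boxtimes\Rep(\underline{GL}_t)$, and one can go on to $\underline{GL}_{t-1}$, $\underline{GL}_{t-2}$, and so on. We ask whether such restrictions can come to an end anywhere other than at $\Vect$ or $\sVect$.

\subsection{Incompressible categories}
Following \cite[Definition 4.3]{BE} and \cite{BEO}, we call a pre-Tannakian category {\it incompressible} if every tensor functor from it to a pre-Tannakian category is fully faithful. In characteristic $p$ the categories $\mathrm{Ver}_{p^n}$ of \cite{BE,BEO} are incompressible. All examples known so far have moderate growth.

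Coulembier, Etingof and Ostrik \cite{CEO} require in addition that the functors send simple objects to simple objects. The two notions agree for finite categories; see \cite[\S\S3.1--3.2]{CEO}. They prove that every category of moderate growth maps to an incompressible one, and conjecture the converse in \cite[\S1.3]{CEO}. They verify it for $\Rep(\underline S_t)$. Coulembier and Sherman \cite{CS} relate the conjecture to simple commutative algebras.

\subsection{Main results}
Let $\kk$ be algebraically closed of characteristic zero.

\begin{introtheorem}\label{main}
For every $t\in\kk$ there is an incompressible pre-Tannakian category $\C$ over $\kk$ with an object $V$ of dimension $t$ on which no Schur functor vanishes. In particular, $V^{\otimes n}$ has length at least $\sqrt{n!}$.
\end{introtheorem}

Thus $V$ remains indecomposable, and has no nonzero morphism to or from $\one$, in every pre-Tannakian category to which $\C$ maps.

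\begin{introcorollary}\label{maincor}
The category $\sVect\boxtimes\C$ is also incompressible. Over $\mathbb C$, each of the categories $\Rep(\underline{GL}_t)$ and $\Rep(\underline P)$ has a tensor functor to an incompressible category.
\end{introcorollary}

\begin{remark}
We do not prove that tensor functors out of $\C$ preserve simple objects. So the conjecture of \cite{CEO} in its stricter formulation remains open. Theorem \ref{main} shows that it cannot be proved by producing new morphisms, which is what the arguments of \cite{CEO} for $\Rep(\underline S_t)$ and of \cite{CS} do.
\end{remark}

\subsection{Construction of the category $\C$}
The category $\C$ is the heart of a $t$-structure on the union of a tower of dg diagram categories. The edges of diagrams carry weights, to be thought of as logarithms of dimensions. The guiding rule is that the rank of a diagram is given by its lightest cut, as for tensor networks \cite{CFSSM}.

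Two operations build the tower. The first adjoins {\it traps}. These force any new morphism to produce infinitely many subobjects of one fixed object, with different classes in the Grothendieck ring. Traps create diagrams with two lightest cuts, called {\it ties}, which obstruct the $t$-structure. The second operation removes a tie by factoring it through a new, infinitesimally lighter object. The work lies in showing that negative Ext groups never appear, and that simple objects, once constructed, stay simple.

Several ingredients are borrowed. Abelian categories were obtained from triangular factorizations of diagrams in \cite{SS,FG}, and non-rigid categories of generic tensors were studied in \cite{Sn}. Our simple objects are modelled on the intermediate extensions of \cite{BBD}. Section \ref{sec:traps} uses the monogamy inequality for minimal cuts from \cite{HHM}.

\subsection{Structure of the paper}
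Section \ref{sec:tower} defines the tower, and Section \ref{sec:pos} proves the vanishing of negative cohomology. Section \ref{sec:ties} constructs simple objects and removes ties. Section \ref{sec:traps} shows that large traps do not disturb the simple objects already constructed. The main results are proved in Section \ref{sec:final}. Appendix \ref{app} contains a basis lemma.

\section{Preliminaries and notation}
\subsection{Tensor categories}
A {\it pre-Tannakian category} is a $\kk$-linear abelian rigid symmetric monoidal category with $\operatorname{End}(\one)=\kk$, finite-dimensional Hom spaces and objects of finite length. A {\it tensor functor} is $\kk$-linear, exact and symmetric monoidal. It is automatically faithful.

For a complex $Q$ we write $Q\geq i$ if $H^jQ=0$ for all $j<i$.

\subsection{Diagrams}
Our dg categories are symmetric monoidal. Their objects are {\it words}, that is, tensor products of {\it letters} from a finite alphabet. We identify words which differ by a reordering. Each letter $c$ has a dual letter $c^*$. We allow $c^*=c$, with a symmetric or skew pairing.

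Morphisms are spanned by {\it diagrams}: graphs whose edges are labelled by letters and whose vertices are labelled by generating morphisms. Closed loops are replaced by scalars. A graph contributes the coinvariants, under its automorphisms, of the tensor product of the spaces of labels. Coinvariants for finite groups are exact, and we omit them from the notation.

For a word $x$, let $\Aut(x)$ be the group permuting equal letters. Let $x_\rho$ be the summand of $x$ attached to an irreducible representation $\rho$ of $\Aut(x)$. From now on an {\it object} is a finite one-sided twisted complex whose {\it terms} are shifts of such summands. To adjoin a closed morphism out of an object is to adjoin one generator for each term, with the differential which makes the morphism closed.

\subsection{Weights and cuts}
Each letter has a weight $w(c)=w(c^*)>0$ in an ordered $\mathbb Q$-vector space, and weights add on words. For a set $S$ of ends of edges in a graph, let $|S|$ be the total weight of the edges with exactly one end in $S$. Checking one edge at a time gives
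\begin{equation}\label{sub}
|S|+|S'|\geq|S\cap S'|+|S\cup S'|,\qquad |S|+|S'|\geq|S\setminus S'|+|S'\setminus S|.
\end{equation}
We identify a vertex with the set of its legs. A {\it cut} of a diagram $y\to x$ is a set $C$ of vertices, and its weight is $|y\cup C|$. By \eqref{sub} the lightest cuts form a lattice.

\begin{definition}
A diagram $y\to x$ is {\it rising} if every cut has weight at least $w(y)$. A rising diagram is
\begin{itemize}
\item a {\it core} if every nonempty cut has weight greater than $w(y)$;
\item a {\it tie} if $w(x)=w(y)$;
\item an {\it atom} if it is a tie with exactly two lightest cuts and no edge joining $y$ to $x$.
\end{itemize}
\end{definition}

Suppose that $u:y\to x$ is rising and every cut of $G:z\to y$ has weight at least $w(y)$. By \eqref{sub}, the cut along $y$ is then lightest in $u\circ G$. If $u$ is a core, it is the lightest cut closest to $x$. In particular, composites of ties are ties.

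\begin{lemma}[\cite{HHM}]\label{mmi}
Fix a set of terminals in a weighted graph. For a subset $S$ of terminals, let $s(S)$ be the least weight of a cut separating $S$ from the other terminals. For disjoint subsets put $I(S:S')=s(S)+s(S')-s(S\cup S')$. Then
$$I(S:S')+I(S:S'')\leq I(S:S'\cup S'').$$
\end{lemma}
\begin{proof}
Take lightest cuts $C_1,C_2,C_3$ for the three pairwise unions. The three sets $(C_i\cap C_j)\setminus C_l$ and the set $C_1\cup C_2\cup C_3$ are cuts for $S,S',S''$ and their union. No edge crosses more of these four sets than it crosses of $C_1,C_2,C_3$.
\end{proof}

\section{The categories $\T_n$}\label{sec:tower}
\subsection{Definition}\label{steps}
We consider towers $\T_0\to\T_1\to\cdots$ with weights in $\Gamma_0\subset\Gamma_1\subset\cdots$. Let $\D_n$ be the homotopy category of objects of $\T_n$. It is triangulated, symmetric monoidal and rigid.

The category $\T_0$ is the oriented Brauer category. It has letters $V,V^*$ of weight $1\in\Gamma_0=\mathbb Q$, no vertices, and loop value $t$. Loops of all later letters have value $0$. The passage from $\T_{n-1}$ to $\T_n$ is a step of one of the three kinds below. Their input involves the complexes $K(y,A)$ and the {\it positive} objects of $\T_{n-1}$, which are defined in Section \ref{frames}.

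\subsubsection*{Free step}
Adjoin a letter $Y$ and its dual, with weight greater than all of $\Gamma_{n-1}$.

\subsubsection*{Trap step}
The input is a triple $(E,Y,d)$. Here $E$ is a positive object with a single heaviest term $x_\rho$, placed in degree $0$, such that $x$ is nonempty and $H^0K(y,E)=0$ for $y\neq x$. Put $\omega=w(x)$. Further, $Y$ is a letter heavier than every multiple of $\omega$, and $d\geq1$.

Adjoin letters $M,U,R,W,P_1,P_2$ and their duals, with
\begin{gather*}
w(M)=2\omega,\quad w(U)=\tfrac32\omega,\quad w(R)=\tfrac37\omega,\quad w(P_1)=20\omega,\quad w(P_2)=\tfrac{239}{10}\omega,\\
w(W)=w(Y)-d\left(\tfrac{11}5+\tfrac37\right)\omega.
\end{gather*}
Adjoin closed morphisms of degree $0$
\begin{gather*}
z:E\otimes M\to U,\qquad q_1,q_2:M\to U,\qquad f:\widehat N^{\otimes d}\otimes R^{\otimes d}\otimes W\to Y,\\
g_1:E^{\otimes4}\otimes P_1\otimes P_2\to\one,\qquad g_2:R^{\otimes 9}\otimes P_1\otimes P_2\to\one,
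\end{gather*}
where $\widehat N=\operatorname{Cone}(z)[-1]$.

Thus an $f$-vertex has $d$ {\it slots}. A slot is either {\it hard}, with input $E\otimes M$, or {\it soft}, with input $U$ and degree $1$. The differential turns a hard slot into a soft slot preceded by $z$.

\subsubsection*{Factorization step}
The input consists of positive objects $L,L'$ and a closed morphism $\theta:L\otimes L'\to\one$ of degree $0$. The objects $L,L'$ each have a single heaviest term, the {\it top} term. These are $X_\rho[-a]$ and $(X'^*)_{\rho'}[-b]$, with $w(X)=w(X')$. We require the top component of $\theta$ to give a nonzero class $\beta$, of degree $j=a+b$, in the complex of atoms $X\to X'$.

Put $\Gamma_n=\Gamma_{n-1}\oplus\mathbb Q\eps_n$, where $\eps_n>0$ is smaller than all positive elements of $\Gamma_{n-1}$. Adjoin letters $Z,Z^*$ of weight $w(X)-\eps_n$ and closed morphisms $p:L\to Z$, $p':L'\to Z^*$ of degree $0$. Adjoin a morphism $h:L\otimes L'\to\one$ of degree $-1$ with
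$$dh=\theta-ev\circ(p\otimes p').$$
There is one special case, when $j=0$ and the two top terms coincide. We then require that $L'=L$ and that $\theta$ be symmetric or skew. We take $Z^*=Z$ and $p'=p$, and give the pairing on $Z$ and the morphism $h$ the symmetry of $\theta$.

Finally we impose relations. Components of $p$ and $p'$, from this or any earlier step, are called {\it $p$-vertices}. The output $Z$ or $Z^*$ of a $p$-vertex is its {\it stem}.
\begin{itemize}
\item A $p$-vertex is {\it defective} if it is not top, or if one of its inputs is joined to the stem of a defective vertex.
\item A {\it pair} is an $h$-vertex, or two $p$-vertices joined by their stems.
\item A pair is {\it bad} if it involves a term which is not top, or if one of its inputs is joined to the stem of a defective vertex.
\end{itemize}
We obtain $\T_n$ by setting to zero all diagrams with a bad $h$-vertex, and their differentials.

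\subsection{Admissible diagrams}
Every defective vertex $v_1$ begins a {\it chain} $v_1,\dots,v_r$, in which the stem of $v_{i+1}$ is joined to an input of $v_i$ and only $v_r$ is not top. A {\it cluster} is a bad pair which is not top, or a top bad pair together with one chain attached to it. A diagram is {\it admissible} if it has no bad pair.

\begin{lemma}\label{basis}
The morphism spaces of $\T_n$ are the direct sums of the contributions of admissible graphs. Any other diagram is reduced to admissible ones by repeatedly replacing a cluster by a linear combination of diagrams with the same legs.
\end{lemma}

The proof is in Appendix \ref{app}. From now on diagrams are admissible unless we say otherwise.

For a factorization step $g$, let $\Omega_g$ be the convex subgroup generated by $\eps_g$. These groups decrease with $g$, and $\Omega_g\cap\Gamma_{g-1}=0$. Let $\Omega_\infty$ be the largest of them, or $0$ if there is none. By induction, no letter has weight in $\Omega_\infty$. When we work in $\T_n$, the symbol $\Omega$ denotes $0$ or some $\Omega_g$ with $g\geq n$.

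\begin{lemma}\label{stem}
In a possibly inadmissible diagram, a cut crossing the stem of a defective vertex can be made strictly lighter modulo $\Omega$ by moving vertices of a chain. Hence no lightest cut splits a cluster, and gluing admissible diagrams along a cut which is lightest in the result gives an admissible diagram.
\end{lemma}
\begin{proof}
Let $v_i$ be the last vertex of the chain whose stem is crossed, and move $v_i,\dots,v_r$ to the other side. Suppose that $v_r$ comes from step $g$. Its input is lighter than the top input by some positive $\delta\in\Gamma_{g-1}$. The weight of the cut changes by at most $-\delta$ plus a sum of elements $\eps_{g'}$ with $g'\geq g$. This is negative modulo $\Omega$.
\end{proof}

\begin{lemma}\label{finite}
Let $H$ be a convex subgroup. Call a letter {\rm large} if its weight is not in $H$, and a vertex {\rm large} if it has a large leg.
\begin{enumerate}
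\item The number of large vertices of a diagram is at most a constant times the number of large letters on its boundary.
\item For fixed $x$, the number of large vertices in a rising diagram $y\to x$ is bounded independently of $y$.
\end{enumerate}
The bounds depend only on $n$, on $x$, and on the large legs of the generators with their weights modulo $H$.
\end{lemma}
\begin{proof}
(1) Going from the last step to the first, replace each pair by a fixed atom $X\to X'$ occurring in its class $\beta$. The boundary of an atom contains no stem of a defective vertex, so the result is admissible. At each step the number of large vertices is at worst halved.

In the resulting diagram each vertex has a distinguished leg: $M$ for $z$ and $q_i$, $W$ for $f$, $P_1$ for $g_i$, and the stem for a $p$-vertex. This leg is large if the vertex is large. It can end only on the boundary or at a vertex from a later step. Descending induction on the step gives the bound.

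(2) The letters lie in finitely many archimedean classes, which we treat in decreasing order. Suppose that the number of vertices with a leg of class greater than $\kappa$ is bounded, and let $C$ be the set of the other vertices. Since $|y\cup C|\geq w(y)$, the edges from $y$ to $C$ weigh no more than the edges from $C$ to $x$ and to the vertices outside $C$. So boundedly many letters of $y$ of class $\kappa$ end in $C$. The remaining letters of class at least $\kappa$ end in $x$ or at vertices outside $C$, so they are also bounded in number. Now apply (1).
\end{proof}

Take $H=0$. We see that morphism complexes are finite-dimensional, that $\Hom_{\T_n}(\one,\one)=\kk$, and that only finitely many words have a rising diagram to a given word. Moreover,
\begin{equation}\label{acyc}
\text{there is no tie $y\to y$ with a vertex, even modulo $\Omega$.}
\end{equation}
Indeed, all powers of such a tie would be admissible by Lemma \ref{stem}, contrary to (1).

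\subsection{Frames and patterns}\label{frames}
For the induction in Section \ref{sec:pos} we must attach diagrams to the vertices of later steps, and follow several families of cuts at once.

A {\it frame} over $\T_n$ is a finite set of {\it nodes}. A node has {\it legs}, labelled by weighted letters which need not belong to $\T_n$. It also has {\it ports}, labelled by objects of $\T_n$. A diagram on the frame is a diagram from $\one$ to the tensor product of all the labels, drawn with its ends attached to the nodes. The frame carries two further kinds of data.

A {\it test} $\tau$ consists of a node $o_\tau$, a set $\ell_\tau$ of its legs, and a set $F_\tau$ of nodes not containing $o_\tau$. The sets $\ell_\tau$ are disjoint, and $o_\tau\in F_\sigma$ implies $F_\tau\subset F_\sigma$. A {\it $\tau$-cut} is a set $C$ consisting of vertices and of nodes from $F_\tau$. Its {\it excess} is
$$e_\tau(C)=|\ell_\tau\cup C|-w(\ell_\tau)\pmod\Omega.$$
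It is {\it tight} if its excess is zero.

A {\it mark} is a triple $(u,v,\gamma)$ belonging to a distinguished test $\tau_0$, whose node lies in no $F_\tau$. Here $\gamma$ is a weight, and $u,v$ are nodes which lie in $F_\tau$ only for $\tau=\tau_0$. They are joined by an edge with its own letter, infinitely heavier than all letters of the tower. So no tight cut separates them. The mark is {\it active} if some $\tau_0$-cut containing $u$ but not $v$ has excess at most $\gamma$ modulo $\Omega_\infty$. Marks are needed only in Section \ref{sec:traps}.

\begin{definition}
Let $G$ be a diagram on a frame with no cut of negative excess. Its {\it $\Omega$-pattern} is the isomorphism class of the following data:
\begin{enumerate}
\item the edges which cross some tight cut, with their letters and their incidences with legs of nodes;
\item the tight cuts of each test, each recorded by the nodes and the ends of these edges which it contains;
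\item the pairs of legs of nodes which are joined by an edge;
\item the active marks.
\end{enumerate}
\end{definition}

\begin{lemma}\label{mono}
Diagrams with a cut of negative excess span a subcomplex. The quotient has a finite filtration whose graded pieces $Q_\pi$ are spanned by the diagrams with a given pattern $\pi$.
\end{lemma}
\begin{proof}
A term $G'$ of $dG$ is obtained by expanding one vertex or port into a diagram and then replacing clusters. By Lemma \ref{stem}, each cut of $G$ gives a cut of $G'$ with the same nodes and no greater weight.

Suppose that $G'$ has no cut of negative excess. Then this gives a map of lattices of tight cuts which preserves the word along each cut. It is injective by \eqref{acyc}. If it is bijective, then the edges in (1) can only merge, while incidences, joined pairs and active marks can only be gained. So the differential never returns to a pattern which it has left.
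\end{proof}

The basic example has two nodes. The {\it source} has legs $y^*$ and carries the only test, with $\ell_\tau$ consisting of all its legs and $F_\tau=\emptyset$. The {\it target} has a port $A$, or legs $x$. With $\Omega=0$ we obtain complexes
$$K(y,A),\qquad\Lambda(y,x),\qquad\I(y,x),$$
spanned by cores, ties and atoms respectively. We add a subscript $n$ when the stage matters, and write $\I^\Omega$ for atoms modulo $\Omega$.

The argument of Lemma \ref{mono} shows that $K(y,-)$ is a dg functor, a quotient of $\Hom(y,-)$. We have $K(\emptyset,A)=\Hom(\one,A)$ and $K(x,x)=\Lambda(x,x)=\kk\Aut(x)$. If $y\neq x$ and $w(y)\geq w(x)$, then $K(y,x)=0$.

\begin{definition}
An object $A$ is {\it positive} in $\T_n$ if $K_n(y,A)\geq0$ for all words $y$.
\end{definition}

\section{The positivity theorem}\label{sec:pos}
\subsection{Statement}
\begin{theorem}\label{pos}
Consider a frame over $\T_n$ in which each port is an object of some $\T_m$, $m\leq n$, and is positive there. Let $\Omega$ be $0$ or $\Omega_g$ with $g>n$. Then $Q_\pi\geq0$ for every $\Omega$-pattern $\pi$.
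\end{theorem}

The proof uses three reductions, which remove ports, atoms and pairs.

\subsection{Three reductions}
\begin{lemma}\label{port}
Let $\Omega\cap\Gamma_n=0$, and let $A$ be a port of a node $o$. Then $Q_\pi$ is filtered by complexes $Q_{\pi'}\otimes K(y,A)$. Here $\pi'$ is a pattern for the frame in which the port is replaced by legs $y$, carrying a new test $\tau$ with $F_\tau=\emptyset$.
\end{lemma}
\begin{proof}
Given a diagram, consider the sets of vertices $B$ which minimize $|\text{port}\cup B|$, and take the smallest one. Let $y$ be the word along it. Then $B$ is a core from $y$ to a term of $A$. The remaining diagram has no $\tau$-cut of negative excess. Conversely, any two such diagrams glue to an admissible diagram from which they are recovered in this way.

Let $C$ be a cut for one of the original tests which splits $B\cup\{o\}$. By \eqref{sub} and the minimality of $B$, the cut $C\cup B$ (if $o\in C$) or $C\setminus B$ (if $o\notin C$) is lighter than $C$ by at least a positive element of $\Gamma_n$. It contains the same nodes. So the pattern of the glued diagram is determined by $\pi'$.

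Say that $y'$ follows $y$ if $y'$ is lighter, or if there is a tie $y\to y'$ with a vertex. This is a strict partial order by \eqref{acyc}. A term of the differential either is a term of the tensor product differential, or replaces $y$ by a word which follows it.
\end{proof}

A {\it block} of a diagram is a set $B=C_1\setminus C_0$, where $C_0\subsetneq C_1$ are tight cuts of one test, with the same nodes and with no tight cut between them. A block is an atom modulo $\Omega$.

\begin{lemma}\label{block}
Distinct blocks are disjoint. Replacing a block by another atom modulo $\Omega$ with the same boundary preserves the pattern. Hence
$$Q_\pi=Q_{\pi^\circ}\otimes\bigotimes_{B}\I^\Omega(X_B,X'_B),$$
where $X_B,X'_B$ are the source and target of $B$. The pattern $\pi^\circ$ is obtained by turning each block into a node belonging to every $F_\tau$. It has no blocks.
\end{lemma}
\begin{proof}
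Let $B=C_1\setminus C_0$ belong to the test $\sigma$, and replace it by any atom, again called $B$. Cuts which do not split $B$ keep their excess. Let $C$ be a $\tau$-cut splitting $B$.

If $\tau=\sigma$, two applications of \eqref{sub} give
$$e_\sigma(C)\geq e_\sigma(C\cap C_0)+e_\sigma(C_0\cup(C\cap B))+e_\sigma(C\cup C_1).$$
The middle term is positive because $B$ is an atom. The outer terms are nonnegative. So every $\sigma$-cut splitting $B$ has positive excess.

If $\tau\neq\sigma$, then \eqref{sub} gives
$$e_\tau(C)\geq\begin{cases}
e_\tau(C\cap C_0)+e_\sigma(C\cup C_0)&\text{if }o_\tau\in C_0,\\
e_\tau(C\cup C_1)+e_\sigma(C\cap C_1)&\text{if }o_\sigma\in C,\\
e_\tau(C\setminus C_1)+e_\sigma(C_1\setminus C)&\text{otherwise.}
\end{cases}$$
The conditions on the sets $F_\tau$ ensure that these are cuts for the tests indicated. In each line the second cut splits $B$ and the first does not.

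Thus $C$ is strictly heavier than a $\tau$-cut which does not split $B$. If $\tau=\tau_0$ and $C$ contains $u$ but not $v$, for a mark $(u,v,\gamma)$, the lighter cut can be chosen with the same property. For $\sigma=\tau_0$ this holds because $u,v$ lie on the same side of $C_0$. For $\sigma\neq\tau_0$ it holds because the first case does not occur and $u,v\notin C_1$.

So no tight cut splits a block, and the pattern is preserved. The new diagram is admissible by Lemma \ref{stem}.
\end{proof}

\begin{lemma}\label{pairs}
Let step $n$ be a factorization step and $\Omega=\Omega_n$. Here ``pair'' refers to pairs of step $n$, and ``old'' refers to $\T_{n-1}$.
\begin{enumerate}
\item Suppose that all ports are old and $\pi$ has no blocks. Then $Q_\pi$ is quasi-isomorphic to its subcomplex of diagrams without pairs.
\item For old words $y,x$, the complex $\I^\Omega_n(y,x)$ is quasi-isomorphic to the cone of the map $h\mapsto\beta$ into $\I_{n-1}(y,x)$. Its source is spanned by the top $h$-vertex, read as $X\to X'$ or as $X'^*\to X^*$, and is zero for other $(y,x)$.
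\item The only atoms modulo $\Omega$ with a new letter on the boundary are the top $p$-vertices
$$X\to Z,\qquad X'^*\to Z^*,\qquad Z^*\to X^*,\qquad Z\to X',$$
of degrees $a,b,a,b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Modulo $\Omega$, the stem of a top $p$-vertex weighs as much as its inputs. So if a cut crosses the stem, moving the vertex does not increase the weight. If the cut is tight, the vertex is therefore a block. Together with Lemma \ref{stem}, this proves (3).

It also shows that, in the absence of blocks, exchanging an $h$-vertex with two joined $p$-vertices preserves the pattern. Filter $Q_\pi$ by the number of pairs, and then by the degree plus the number of $h$-vertices of step $n$. Only the part $h\mapsto-ev(p\otimes p')$ of the differential remains. A graded piece with $r\geq1$ pairs is the $r$-th tensor power of an acyclic complex, tensored with a graded vector space. This proves (1).

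The same argument applies to atoms between old words, with one exception. A single $h$-vertex, read as in (2), is an atom, while the corresponding two $p$-vertices are not. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{pos}}
We use induction on $n$. By Lemma \ref{port} we may remove all ports with $m=n$. For $n=0$ the remaining complex lies in degree $0$. A free step adds no vertices, so there is nothing to prove.

For a trap step, filter by the number of soft slots, and fix the new vertices. Regard them as nodes belonging to every $F_\tau$, with ports $E$. Soft slots raise the degree. So $Q_\pi$ is filtered by complexes $Q_{\pi'}[-i]$ with $i\geq0$, for frames over $\T_{n-1}$.

For a factorization step, filter $Q_\pi$ by $\Omega_n$-patterns, which determine the $\Omega$-pattern, and apply Lemma \ref{block}. By Lemma \ref{pairs}(1), we may discard the diagrams of $Q_{\pi^\circ}$ with pairs of step $n$. The remaining new $p$-vertices have stems ending at nodes. Regard them as nodes belonging to every $F_\tau$, with ports $L,L'$. By induction $Q_{\pi^\circ}\geq0$.

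It remains to treat the atoms. Those of Lemma \ref{pairs}(3) have degree $a$ or $b$, and these are nonnegative since $L,L'$ are positive. In Lemma \ref{pairs}(2) we have $\I_{n-1}\geq0$ by induction, and $h$ has degree $j-1$. If $j=0$, the map $h\mapsto\beta$ is injective in cohomology; this is the reason for the special case in Section \ref{steps}. So the cone is $\geq0$. \qed

\begin{corollary}\label{poscor}
\begin{enumerate}
\item We have $\I(y,x)\geq0$ and $\Lambda(y,x)\geq0$. Words are positive, and tensor products of positive objects are positive. A positive object stays positive at all later stages.
\item The functor $\D_{n-1}\to\D_n$ is fully faithful.
\item For any objects $A,A'$, the complex $\Hom(\one,A\otimes A')$ is filtered by the complexes
$$K(y,A)\otimes\Lambda(y^*,y')\otimes K(y',A'),\qquad w(y)=w(y'),$$
with the lighter pieces forming subcomplexes.
\end{enumerate}
\end{corollary}
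\begin{proof}
Part (1) is Theorem \ref{pos} for the basic example, allowing several ports at the target. For (2), a diagram between old words cannot contain a vertex of a new trap, since a leg $M$, $W$ or $P_1$ would have nowhere to end. For a factorization step, apply Lemma \ref{pairs}(1) to a frame without tests. For (3), apply Lemma \ref{port} twice.
\end{proof}

\section{Simple objects and the removal of ties}\label{sec:ties}
\subsection{Intermediate objects}
Write $y\prec x$ if the basic example with source $y$ and target legs $x$ has a $0$-pattern $\pi$ such that $Q_\pi$ is not acyclic. A set $S$ of words is {\it closed} if it is stable under taking subwords and, whenever $y\prec x$,
$$u\otimes x\in S\Rightarrow u\otimes y\in S,\qquad u\otimes x^*\in S\Rightarrow u\otimes y^*\in S.$$

The closure of a finite set is finite. Indeed, these operations do not increase weight, and they give finitely many results from each word by Lemma \ref{finite}. By Dickson's lemma, there is no infinite sequence of distinct words with nonincreasing weights. Now apply K\"onig's lemma.

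Call $(X,X')$ a {\it live tie} if $\I(X,X')$ is not acyclic. Since $\I(X,X')\cong\I(X'^*,X^*)$, a closed set is stable under replacing a subword $X$ by $X'$, and conversely. A word is {\it settled} if none of its subwords is the source or target of a live tie.

\begin{definition}
An object $L$ is {\it intermediate with top $x_\rho[-a]$} if this is its single heaviest term, and $K(y,L)\geq1$ and $K(y,L^*)\geq1$ for all $y$ lighter than $x$.
\end{definition}

Such an object is positive if $a\geq0$. If $a=0$, its dual is positive too.

\begin{lemma}\label{hom}
Let $L$ be intermediate with top $y_\rho$, where $y$ is settled. Suppose that $K(y',A)\geq0$ whenever $w(y')\leq w(y)$. Then
$$\Hom_{\D_n}(L,A)\longrightarrow\Hom_{\Aut(y)}(\rho,H^0K(y,A))$$
is injective. It is bijective if $K(y',A)\geq1$ for all $y'$ lighter than $y$.
\end{lemma}
\begin{proof}
Apply Corollary \ref{poscor}(3) to $L^*\otimes A$. As $y$ is settled, Lemma \ref{block} shows that $\Lambda(y,y')$ is acyclic for $y'\neq y$. So the quotient of weight $w(y)$ is quasi-isomorphic to $\Hom_{\Aut(y)}(\rho,K(y,A))$. The lighter pieces are $\geq1$, and are $\geq2$ under the second hypothesis.
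\end{proof}

Consider intermediate objects with settled tops in degree $0$. By the lemma they have only scalar endomorphisms. Two with the same top are isomorphic, and there are no nonzero morphisms between two with different tops.

\begin{lemma}\label{exist}
Suppose that all words lighter than $x$ in the closure of $x$ are settled. Then for all $\rho$ and $a$ there is an intermediate object with top $x_\rho[-a]$ whose terms lie in that closure. Moreover, $x_\rho$ is an iterated extension of intermediate objects with tops in degree $0$ and in that closure.
\end{lemma}
\begin{proof}
Use induction on the weight within the closure, and start with $A=x_\rho[-a]$. Suppose that $H^iK(y,A)\neq0$ for some $i\leq0$ and some $y$ lighter than $x$. Choose $i$ minimal, and then $y$ of minimal weight. The word $y$ lies in the closure of $x$. Lemma \ref{hom} gives a morphism $L[-i]\to A$ which is injective on $H^iK(y,-)$, where $L$ is intermediate with top a summand of $y$.

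Replace $A$ by the cone. This lowers $\dim H^iK(y,A)$. It changes $K(y',A)$, for $y'\neq y$, only when $y'$ is lighter than $y$, and it creates no cohomology in degrees below $i$. So the process terminates.

The dual $A^*$ is replaced each time by the fibre of a morphism to the positive object $L^*[i]$. This cannot enlarge $H^{\leq0}K(y',A^*)$. We may therefore run the same process for $A^*$ afterwards without spoiling the condition on $A$. If $a=0$, both $A$ and $A^*$ stay positive, so only $i=0$ occurs. This gives the last assertion.
\end{proof}

\subsection{Protected words}
\begin{definition}
A {\it protected set} is a finite set $\PP$ of words, stable under subwords and duals, together with objects $L(x,\rho)$ for $x\in\PP$, such that at the current stage:
\begin{enumerate}
\item[(P1)] $L(x,\rho)$ is intermediate with top $x_\rho$;
\item[(P2)] for $x\in\PP$ and every $y$ we have $\I(y,x)\geq1$, and this complex is acyclic if $y\in\PP$.
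\end{enumerate}
\end{definition}

\begin{proposition}\label{settle}
Given a protected set and finitely many further words, there is a finite sequence of factorization steps after which the protected set can be enlarged to contain these words. The objects $L(x,\rho)$ already chosen are kept. At that stage all protected words are settled, and each $x_\rho$ with $x$ protected is an iterated extension of the chosen objects.
\end{proposition}
\begin{proof}
Take a finite closed set $S$, stable under duals, which contains $\PP$ and the given words. If all its words are settled, we are done by Lemmas \ref{hom} and \ref{exist}. Otherwise we proceed as follows.

{\bf Step 1: the factorization.} Choose a live tie $(X,X')$ in $S$ of minimal weight. Among these, choose one for which the largest possible number of blocks in a tie $X\to X'$ is minimal. Every other graded piece of $\Lambda(X,X')$ is a product of complexes of atoms which are smaller in this ordering. If all factors of such a piece were live, their words would lie in $S$. So these pieces are acyclic, and $\Lambda(X,X')\to\I(X,X')$ is a quasi-isomorphism.

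Choose $\beta\in H^j\I(X,X')$ generating an irreducible representation $\rho\boxtimes\rho'$. By (P2), at most one of $X,X'$ is protected, and neither is if $j=0$. Put $(a,b)=(j,0)$ if $X$ is protected, and $(a,b)=(0,j)$ otherwise.

Lemma \ref{exist} gives intermediate objects $L,L'$ with tops $X_\rho[-a]$ and $(X'^*)_{\rho'}[-b]$. Apply Corollary \ref{poscor}(3) to $L^*\otimes L'^*$. The lighter pieces are $\geq2$, so $\beta$ lifts to a closed morphism $\theta:L\otimes L'\to\one$. In the special case, take $L'=L$, choose $\beta$ to be an eigenvector for transposition, and symmetrize $\theta$ accordingly. Perform the factorization step with these data, and call it step $n$.

{\bf Step 2: $\PP$ remains protected.} Words of equal weight contain equally many letters $Z,Z^*$. In a tie between old words, a cut which is tight modulo $\Omega_n$ cannot cross a new edge, since it would then have negative excess. So it is tight. Hence $\I_n(y,x)$, for $x$ old, is the cone in Lemma \ref{pairs}(2).

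This cone differs from $\I_{n-1}(y,x)$ only for $(X,X')$ and its transpose. Passing to it removes the classes generated by $\beta$. It can create new classes only if $j\geq1$ and $(X,\rho)=(X'^*,\rho')$. In that case $X$ is not protected, and at most one copy of $\rho\boxtimes\rho$ is created, in degree $j-1$. This proves (P2). In all cases,
\begin{equation}\label{drop}
\sum_i(i+1)\dim H^i\I(X,X')\quad\text{strictly decreases.}
\end{equation}

For (P1), let $A$ be one of the chosen objects or its dual, with top word $x\in\PP$. By Lemmas \ref{block} and \ref{pairs}, the complex $K_n(y,A)$ is filtered, up to quasi-isomorphism, by products of a complex $K_{n-1}(y',A)$ and of complexes of atoms modulo $\Omega_n$ leading from $y$ to $y'$.

A contribution to $H^0$ requires $y'=x$. If $y\neq x$, it also requires an atom of degree $0$ whose target is a subword of $x$. By (P2) this is not an atom between old words. Nor is it $Z^*\to X^*$ or $Z\to X'$, by the choice of $a$ and $b$. So (P1) holds.

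{\bf Step 3: a new closed set.} Let $S'$ consist of the words which fall into $S$ when $Z$ is replaced by $X$ and $Z^*$ by $X^*$. We may equally use $X'$ in place of $X$. The set $S'$ is finite and stable under duals. We claim that it is closed.

By Lemma \ref{block}, it suffices to treat complexes of atoms modulo $\Omega_n$, and $\Omega_n$-patterns with a single tight cut. Lemma \ref{pairs} handles the atoms. Consider such a pattern for diagrams $y\to x$, where $u\otimes x\in S'$. By Lemma \ref{pairs}(1), we may discard diagrams with pairs of step $n$.

Each new letter of $y$ is then joined directly to $x$. Each remaining new letter of $x$ is joined to another letter of $x$, or is the stem of a $p$-vertex. Delete all these edges and $p$-vertices. What is left is a core $y_0\to x_0$ of $\T_{n-1}$, where $x_0$ contains the input words of the deleted vertices. The only further condition for having a single tight cut is that no deleted top vertex has all its inputs joined directly to $y_0$. This condition is recorded in the pattern.

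Hence, if the original complex is not acyclic, then $y_0\prec x_0$ for some choice of the terms of $L,L'$. These terms lie in the closures of $X$ and $X'^*$. So $u\otimes y\in S'$, because $S$ is closed.

{\bf Step 4: termination.} A {\it path} is a sequence of words, each obtained from the previous one by replacing the source of a live tie by its target. Paths in $S$ do not repeat words, by \eqref{acyc}. For $y\in S$, let $\lambda(y)$ be the greatest length of a path through $y$. Let $m(y)$ be the sum of the numbers in \eqref{drop} over the live ties whose source or target is a subword of $y$.

On passing from $S$ to $S'$, neither number increases for old words. Let $y\in S'$ be new, and let $\bar y\in S$ be obtained by the substitutions $Z\mapsto X'$, $Z^*\mapsto X^*$. Then $m(\bar y)$ strictly decreases, by \eqref{drop}.

Each step of a path through $y$ is composed of the atoms of Lemma \ref{pairs}. It preserves the number of new letters, so it uses an atom other than $Z\to X'$ and $Z^*\to X^*$. The substitution thus turns the path into an old path through $\bar y$ which is at least as long. That path can be extended backwards by $(X,X')$ or its transpose. So the new $\lambda(y)$ is less than the old $\lambda(\bar y)$.

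Therefore the multiset of pairs $(\lambda(y),m(y))$ strictly decreases in the multiset ordering induced by the lexicographic order. This ordering is well-founded, so repeating Steps 1--3 terminates.
\end{proof}

\section{Large traps}\label{sec:traps}
\subsection{Main result on traps}
\begin{proposition}\label{invis}
Fix a protected set in $\T_{n-1}$, and $E,Y$ as in a trap step. For all sufficiently large $d$, the set remains protected after the trap step $(E,Y,d)$.
\end{proposition}
\begin{proof}
Let $Q$ be $K_n(y,A)$, where $A$ is a chosen object or its dual, or let $Q$ be $\I_n(y,x_0)$ with $x_0\in\PP$. If $y$ is an old word, then $Q$ is unchanged by the step. Suppose that $y$ contains a new letter. We know that $Q\geq0$, and must show that $H^0Q=0$.

The target has no new letters. So in a diagram of $Q$ all legs $M,R,W,P_1,P_2$ of vertices end at the source. There is no vertex $g_i$, and no vertex $z$ or $q_i$ whose output ends at the source, since such a vertex would be a cut of negative excess. Thus $Q=0$ unless $y$ has $r\geq1$ letters $W$, and then there are exactly $r$ $f$-vertices. Number their slots $1,\dots,rd$.

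Let $Q_J$ be the subquotient in which the set of soft slots is $J$. By Theorem \ref{pos} for $\T_{n-1}$ we have $Q_J\geq|J|$. It therefore suffices to prove that the map
\begin{equation}\label{soften}
H^0Q_\emptyset\longrightarrow\bigoplus_iH^1Q_{\{i\}}
\end{equation}
is injective.

We describe $Q_\emptyset$ by a frame over $\T_{n-1}$. Besides the source and the target, it has a node for each $f$-vertex and a node for each slot. A slot has a port $E$ and a leg $M$, and is joined to its $f$-node by an infinitely heavy edge, of weight $\mu$ say. The source test may move all slots and $f$-nodes. For each slot $v$, with $f$-node $f(v)$, introduce the mark $(v,f(v),\mu-w(U))$. Call the slot {\it weak} if this mark is active.

Softening a slot changes the weight of its heavy edge to $w(U)$. If the slot is not weak, this creates no new cut of excess at most $0$. For cuts containing $v$ but not $f(v)$, this follows from the definition. A cut containing $f(v)$ but not $v$ becomes strictly lighter when $v$ is added to it.

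Let $Q^{(i)}\subset Q_\emptyset$ be the subcomplex in which the slots $1,\dots,i$ are weak. Let $\overline Q_i$ be the quotient of $Q_\emptyset$ by the diagrams in which slot $i$ is weak. By the previous paragraph, the projection $Q_\emptyset\to\overline Q_i$ factors through softening slot $i$.

The cokernel of the inclusion $Q^{(i-1)}/Q^{(i)}\to\overline Q_i$ is filtered by complexes $Q_\pi$, so it is $\geq0$. Hence this inclusion is injective on $H^0$. By induction on $i$, a class in the kernel of \eqref{soften} comes from $H^0Q^{(rd)}$.

Finally, apply Lemma \ref{port} to all ports in $Q^{(rd)}$. A contribution to $H^0$ requires each port $E$ to be replaced by its top word $x$, and the port $A$, if present, by its top word. By Lemma \ref{count} below there is no such diagram once $d$ is large.
\end{proof}

\subsection{Counting weak slots}
\begin{lemma}\label{count}
Fix a word $x_0$ of $\T_{n-1}$, and let $d$ be large. Consider a rising diagram $y\to x_0$ with $r\geq1$ $f$-vertices, all of whose slots are hard with input $x\otimes M$. Suppose that, for each slot, every set $B$ of old vertices satisfies $|x\cup B|\geq\omega$. Then some slot is not weak.
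\end{lemma}
\begin{proof}
Apply Lemma \ref{finite}(2), with $H$ generated by $\omega$. The only new large legs are the legs $W$ and $Y$ of $f$, and $w(W)\equiv w(Y)$ modulo $H$. So the number of large vertices, and in particular $r$, is bounded independently of $d$.

Work modulo $\Omega_\infty$, and suppose that every slot is weak. Delete the heavy edges. For a set $D$ of slots and $f$-nodes, let $\phi(D)$ be the least excess of a source cut with node set $D$. By \eqref{sub}, the function $\phi$ is submodular. For a set $F$ of $f$-nodes, let $\bar F$ be $F$ together with its slots. Then $\phi(\bar F)\geq0$.

Since the slot $v$ is weak, there is a set $F_v$ not containing $f(v)$ with $\phi(\bar F_v\cup v)\leq-\frac32\omega$. The legs of $v$ weigh $3\omega$, so $\phi(\bar F_v)\leq\frac32\omega$.

Let $F$ be a maximal proper subset of the $f$-nodes with $\phi(\bar F)\leq2\omega|F|$. The empty set satisfies this inequality. Let $\Sigma$ be the set of slots outside $\bar F$, so that $m=|\Sigma|\geq d$. For $v\in\Sigma$ the set $F\cup F_v$ is proper, and $\phi(\bar F\cup\bar F_v)\leq2\omega(|F|+1)$. Hence $F_v\subset F$, and submodularity gives
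\begin{equation}\label{marg}
\phi(\bar F\cup v)-\phi(\bar F)\leq-\tfrac32\omega.
\end{equation}

Now delete also the $M$-edges of the slots in $\Sigma$. Use the notation of Lemma \ref{mmi}, with the nodes as terminals. Let $S$ consist of the source and $\bar F$, and let $S'$ consist of the target and the remaining $f$-nodes. Then \eqref{marg} reads $s(S\cup v)-s(S)\leq\frac12\omega$, and $s(v)=\omega$ by hypothesis. So $I(S:v)\geq\frac12\omega$, and Lemma \ref{mmi} gives
$$I(S:\Sigma)\geq\tfrac12m\omega.$$

On the other hand, $I(S':\Sigma)\leq2c\omega$ with $c$ independent of $d$. To see this, consider the edges which are not large and end at the target or at a large old vertex. Their total weight is at most some such $c\omega$. After they are deleted, every path from $\Sigma$ to $S'$ passes through $S$, and $I(S':\Sigma)$ becomes $0$.

Since $S,S',\Sigma$ partition the terminals,
$$s(S\cup\Sigma)-s(S)=\tfrac12\bigl(I(S':\Sigma)-I(S:\Sigma)\bigr)\leq c\omega-\tfrac14m\omega.$$
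Restoring the $M$-edges contributes $-2m\omega$. Adding an $f$-node to a cut costs at most $w(Y)-w(W)-d\,w(R)=\frac{11}5d\omega$. So for the set $D$ of all slots and $f$-nodes,
$$0\leq\phi(D)\leq2r\omega+c\omega+\left(-\tfrac14-2+\tfrac{11}5\right)m\omega=\left(2r+c-\tfrac m{20}\right)\omega.$$
This is false for large $d$.
\end{proof}

\subsection{The monomorphisms in a trap}
\begin{lemma}\label{monos}
After a trap step, the following morphisms, adjoint to the generators, have positive cones, provided that $E^*$ is positive:
$$U^*\oplus U^*\to M^*,\qquad R^{\otimes9}\otimes P_1\to P_2^*,\qquad P_2\to(E^*)^{\otimes4}\otimes P_1^*,\qquad \widehat N^{\otimes d}\otimes W\to(R^*)^{\otimes d}\otimes Y.$$
\end{lemma}
\begin{proof}
The only cores into $U^*$, $R^{\otimes9}\otimes P_1$ and $P_2$ are permutations. Indeed, no vertex has output $R$, $P_1$ or $P_2$. A vertex with input $U$ would force the heavier letter $W$ into the source.

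So for the first three maps it suffices to show injectivity on these permutations in $H^0K$. For the first two this holds because $w(U)<w(M)$ and $9w(R)+w(P_1)<w(P_2)$. Thus $q_1,q_2,g_2$ are cores, and they do not occur in any differential. For the third we use $w(P_2)<4\omega+w(P_1)$. Pass to the quotient spanned by diagrams in which the top term of $g_1$ is joined directly to the top term of the target. There $g_1$ is nonzero.

For the last map, every term of the source is lighter than the target, because $3-\frac{11}5-\frac37<\frac37$. So composition with $f$ identifies $K(y,\widehat N^{\otimes d}\otimes W)$ with the span of the cores in which all letters of the target are joined directly, in order, to one $f$-vertex. Regard the new vertices as nodes. This condition is then part of the pattern, so the cokernel is $\geq0$ by Theorem \ref{pos}.
\end{proof}

\section{The category $\C$}\label{sec:final}
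\subsection{Construction}
Let $L=L(x,\rho)$ be a chosen object, with $x$ nonempty. The space $\Hom_{\D_n}(\one,L[1])$ is finite-dimensional, and is independent of $n$ by Corollary \ref{poscor}(2). Let
$$L\to E_L\to\Hom(\one,L[1])\otimes\one$$
be the universal extension. Both $E_L$ and $E_L^*$ are positive. We have $H^0K(\emptyset,E_L)=\Hom(\one,E_L)=0$, and $K(y,E_L)=K(y,L)$ for nonempty $y$. So $E_L$ is a valid input for a trap step as long as $x$ is protected.

Start from $\T_0$ with only the empty word protected. In round $i=1,2,\dots$ do the following.
\begin{enumerate}
\item Use Proposition \ref{settle} to protect all words of length at most $i$ in the letters existing at the start of the round.
\item For each object $L\neq\one$ chosen so far which has no letter $Y_L$ yet, adjoin one by a free step. Protect $Y_L$ and $Y_L^*$, each being its own chosen object.
\item For each $L$ which has a letter $Y_L$, perform a trap step $(E_L,Y_L,d)$. Take $d\geq i$ divisible by $9$ and large enough for Proposition \ref{invis}.
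\end{enumerate}
Let $\D$ be the union of the categories $\D_n$. Let $\C\subset\D$ be the closure of the chosen objects under extensions.

\begin{proposition}
The category $\C$ is pre-Tannakian, and its simple objects are the $L(x,\rho)$. No Schur functor vanishes on $V$.
\end{proposition}
\begin{proof}
The chosen objects generate $\D$, by Proposition \ref{settle}. They and their duals are positive, so there are no negative Ext groups between them. By Lemma \ref{hom} and full faithfulness, their endomorphisms are scalars, and there are no nonzero morphisms between distinct ones.

These properties define a simple-minded collection. The closure of such a collection under extensions is the heart of a bounded $t$-structure, and the collection is its set of simple objects; see \cite[1.3.14]{BBD} and \cite[Proposition 2.5]{J}.

If $A$ is positive, then $\Hom(L[i],A)=0$ for all simple $L$ and $i>0$. So $A\in\D^{\geq0}$. Duality preserves $\C$, and hence exchanges $\D^{\geq0}$ and $\D^{\leq0}$. Thus $\C$ consists of the objects $A$ such that $A$ and $A^*$ are positive at some stage. By Corollary \ref{poscor} it is closed under tensor products. Hom spaces are finite-dimensional, and $\operatorname{End}(\one)=\kk$.

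Finally, $x_\rho\neq0$ for every $x$ and $\rho$, because $K(x,x_\rho)=\rho$.
\end{proof}

Note also that $\operatorname{Ext}^1_\C(\one,\one)=0$, since $\Hom_{\T_n}(\one,\one)=\kk$.

\subsection{Incompressibility}
\begin{proposition}\label{novec}
Let $F:\C\to\mathcal A$ be a tensor functor to a pre-Tannakian category. Then $\Hom(\one,FE_L)=0$ for every simple $L\neq\one$.
\end{proposition}
\begin{proof}
Write $E=E_L$ and $Y=Y_L$, and consider one of the traps $(E,Y,d)$. Put $N=\ker z=H^0\widehat N$. By Lemma \ref{monos}, we have in $\C$
\begin{gather}
M\twoheadrightarrow U\oplus U,\qquad R^{\otimes9}\otimes P_1\hookrightarrow P_2^*,\qquad P_2\hookrightarrow(E^*)^{\otimes4}\otimes P_1^*,\label{aux}\\
N^{\otimes d}\otimes W\hookrightarrow(R^*)^{\otimes d}\otimes Y,\qquad N^{\otimes d}\otimes R^{\otimes d}\otimes W\twoheadrightarrow Y.\label{fmaps}
\end{gather}
The last map is onto because it is nonzero and $Y$ is simple.

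Apply $F$, and omit it from the notation. In the Grothendieck ring of $\mathcal A$, write $\alpha\leq\alpha'$ if $\alpha'-\alpha$ is the class of an object. Write $\alpha\preceq\alpha'$ if $\alpha\xi\leq\alpha'\xi$ for the class $\xi$ of some nonzero object. On classes of objects, $\preceq$ is transitive and multiplicative, and nonzero factors can be cancelled. On integers it is the usual order. Put $\nm A=[A][A^*]$. Then \eqref{aux} gives
\begin{equation}\label{RE}
2[U]\leq[M],\qquad\nm R^9\preceq\nm E^4.
\end{equation}

Suppose that $v:\one\to E$ is nonzero, hence injective. Let $J\subset M$ be the kernel of $z\circ(v\otimes\mathrm{id}):M\to U$. Then $v$ embeds $J$ in $N$, and $2[J]\geq[M]$. Since $[E]\geq1$, we also have
$$2[N]\geq2[E][M]-[M]\geq[E][M],\qquad [N]\leq[E][M]\leq2[E][J].$$
Therefore
\begin{equation}\label{NJ}
\nm E\nm M\leq4\nm N,\qquad\nm N\leq4\nm E\nm J.
\end{equation}

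Let $I_d\subset Y$ be the image of $J^{\otimes d}\otimes R^{\otimes d}\otimes W$. The first map in \eqref{fmaps} restricts to an embedding $J^{\otimes d}\otimes W\hookrightarrow(R^*)^{\otimes d}\otimes I_d$. In particular $I_d\neq0$. Together with \eqref{fmaps} and \eqref{NJ}, this gives
\begin{align*}
\nm E^d\nm{I_d}&\leq\nm E^d\nm M^d\nm R^d\nm W\leq4^d\nm N^d\nm R^d\nm W\leq4^d\nm R^{2d}\nm Y,\\
\nm Y&\leq\nm N^d\nm R^d\nm W\leq4^d\nm E^d\nm J^d\nm R^d\nm W\leq4^d\nm E^d\nm R^{2d}\nm{I_d}.
\end{align*}
For $d=9e$ we conclude from \eqref{RE} that
\begin{equation}\label{squeeze}
\nm E^e\nm{I_{9e}}\preceq4^{9e}\nm Y,\qquad\nm Y\preceq4^{9e}\nm E^{17e}\nm{I_{9e}}.
\end{equation}

These inequalities hold for infinitely many $e$, with the same $E$ and $Y$. As $Y$ has finite length in $\mathcal A$, its subobjects have finitely many classes. So there is an $e$ with $[I_{9e'}]=[I_{9e}]$ for arbitrarily large $e'$. By \eqref{squeeze},
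$$\nm E^{e'-17e}\preceq4^{9(e+e')}.$$

The algebra $\kk S_m$ acts faithfully on $E^{\otimes m}$, as one sees on $K(x^{\otimes m},E^{\otimes m})$. Hence $\nm E^m\geq m!$. We obtain $(e'-17e)!\leq4^{9(e+e')}$, which is false for large $e'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $F:\C\to\mathcal A$ is not full. By rigidity, some morphism $v:\one\to FA$ does not come from $\C$. Choose $A$ of minimal length. If $A$ is simple, then $A\neq\one$ and $A\subset E_A$. This contradicts Proposition \ref{novec}.

Otherwise let $L\subset A$ be simple. By minimality, the image of $v$ in $F(A/L)$ is nonzero and comes from a morphism $\one\to A/L$. Again by minimality, this morphism is an isomorphism, and the extension $0\to L\to A\to\one\to0$ does not split. So $L\neq\one$ and $A$ embeds in $E_L$, which is again a contradiction.

Finally, every Schur functor is nonzero on $V$. So the length of $V^{\otimes n}$ is at least the sum of the dimensions of the irreducible representations of $S_n$, which is at least $\sqrt{n!}$.
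\end{proof}

\subsection{Deligne categories}
\begin{proof}[Proof of Corollary \ref{maincor}]
Let $F$ be a tensor functor from $\sVect\boxtimes\C$ to a pre-Tannakian category, and let $\Pi\one$ be the odd line. By Theorem \ref{main}, it suffices to show that every morphism $v:F(\Pi\one)\to FA$, with $A\in\C$, is zero.

The morphism $v\otimes v:\one\to F(A\otimes A)$ comes from a morphism $A^*\to A$ in $\C$. If $v\neq0$, the image $L$ of that morphism satisfies $FL\cong F(\Pi\one)$. So $L$ is invertible of dimension $-1$. But if $L=L(x,\rho)$ with $x$ nonempty, then $H^0K(x\otimes x^*,L\otimes L^*)\neq0$, so $L\otimes L^*\not\cong\one$. Thus $\one$ is the only invertible object of $\C$, and $v=0$.

An object of dimension $t$ on which no Schur functor vanishes determines a tensor functor from $\Rep(\underline{GL}_t)$ \cite{D2,EHS}. Apply this to $V$.

By \cite[Theorem 1]{ES}, an object with a non-degenerate odd symmetric form on which no Schur functor vanishes determines a tensor functor from $\Rep(\underline P)$. Apply this to $V\oplus\Pi V^*$ in $\sVect\boxtimes\C$.
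\end{proof}

\appendix
\section{Proof of Lemma \ref{basis}}\label{app}
Only a factorization step imposes relations. First adjoin $Z,p,p',h$ freely to $\T_{n-1}$. The resulting morphism spaces are direct sums over graphs whose older pairs are not bad. Below, pairs and $h$-vertices are those of step $n$.

Let $J_i$ be the span of the diagrams which have at least one bad pair and exactly $i$ bad $h$-vertices. Put $J=\bigoplus_{i\geq1}J_i$. A $p$-vertex has only one stem, so chains attached to different pairs are disjoint. In particular, replacing an older cluster does not touch a chain attached to an $h$-vertex. Hence $J$ is a tensor ideal, and $dJ_i\subset J$ for $i\geq2$. We must show that the admissible diagrams span a complement of the dg ideal $J+dJ$.

Call one diagram {\it lower} than another if it has fewer pairs, or as many pairs and more $h$-vertices. This order is well-founded. Let $\partial$ be the part of $d$ which turns a bad $h$-vertex into two joined $p$-vertices. The sequence
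$$J_2\xrightarrow{\partial}J_1\xrightarrow{\partial}J_0\to0$$
is exact, being the end of a sum of positive tensor powers of an acyclic two-term complex. For a diagram $G\in J_1$, the element $dG$ is congruent modulo $J$ to $\partial G$ plus lower terms.

Surjectivity of $\partial$ now shows, by induction, that admissible diagrams span the quotient. The relation used is the differential of a single cluster containing an $h$-vertex. So the reduction has the form stated in the lemma.

For independence, suppose that $\xi\in J$ and that $d\xi$ is congruent modulo $J$ to a combination $\eta$ of admissible diagrams. We may assume that $\xi\in J_1$. Since $\eta$ has no component in $J_0$, the highest part of $\xi$ is killed by $\partial$. It therefore equals $\partial\xi'$ for some $\xi'\in J_2$.

Replace $\xi$ by the component of $\xi-d\xi'$ in $J_1$. This does not change $d\xi$ modulo $J$, and it lowers the highest part of $\xi$. By induction we reach $\xi=0$, so $\eta=0$. \qed

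\end{document}
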